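# The noncommutative residue of a projection vanishes on every filtered manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the noncommutative residue vanishes on all idempotents of order zero in the pseudodifferential calculus of a closed filtered manifold. The same holds for the equivariant residues localized at the elements of a compact symmetry group. Consequently, the eta function of every self-adjoint Rockland differential operator is regular at the origin. This extends the theorem of Atiyah–Patodi–Singer, Gilkey and Wodzicki to hypoelliptic operators, and answers questions of Ponge and of Biquard–Herzlich–Rumin.

## 1. Introduction

A *filtered manifold* is a manifold $M$ with subbundles $0=H^0\subset H^1\subset\dots\subset H^N=TM$ whose sections satisfy $[H^i,H^j]\subset H^{i+j}$. Examples are contact and CR manifolds, foliations, equiregular sub-Riemannian manifolds and regular parabolic geometries.

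Such a manifold carries a pseudodifferential calculus $\Psi_H^*$ [EY2], in which Rockland operators take the place of elliptic ones. If $M$ is closed, the calculus has a noncommutative residue [Po2, DH]. The case where $H^1$ is a hyperplane bundle and $H^2=TM$ is the Heisenberg calculus.

The eta function of a self-adjoint Rockland operator may a priori have a pole at $0$. The coefficient of this pole is proportional to the difference of the residues of two projections. The problem is whether such residues vanish.

### Previous results

- For the trivial filtration, regularity of the eta function is due to Atiyah–Patodi–Singer [APS] in odd dimensions and Gilkey [Gi] in even dimensions. Wodzicki [Wo] proved vanishing for all projections. Equivariant eta functions of Dirac operators were treated by Donnelly [Do] and Zhang [Zh].
- On contact manifolds, Boutet de Monvel [BdM] proved vanishing for generalized Szegő projectors.
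- Biquard, Herzlich and Rumin proved regularity for the middle operator of Rumin's complex in dimension $3$. They asked about dimension $4n-1$ [BHR, Remark 9.3]. Albin and Quan [AQ] later compared the eta invariant of this operator with the Riemannian one up to a local term. Haller [Ha] studied its analogue for $(2,3,5)$ distributions.
- Ponge [Po1] used residues of Heisenberg projections to define CR and contact invariants. He showed that these residues give a homomorphism $\rho_R$ on the $K_0$-group of the symbol algebra, and posed the problem of whether $\rho_R$ vanishes identically [Po1, Introduction and Appendix].

I know of no previous solution of Ponge's problem, and of no general vanishing theorem for filtrations of higher depth.

### New results

Throughout, $M$ is a closed filtered manifold, $G$ is a compact Lie group acting on $M$ and preserving the filtration, $g\in G$, and $E$ is a Hermitian $G$-bundle. In §2 we define a localized residue $\operatorname{res}_g$ on $\Psi_H^0(M;E)$ and show that

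$$\operatorname{res}_g A=\operatorname{Res}_{z=0}\operatorname{Tr}(gA\Delta^{-z/m})\tag{1}$$

for every nonnegative Rockland differential operator $\Delta$ of order $m>0$. For $g=1$ this is the residue of [Po2, DH].

**Theorem A.** *Let $P\in\Psi^0_H(M;E)$ be $G$-invariant, with $P^2-P$ smoothing. Then $\operatorname{res}_gP=0$.*

There is no assumption on dimension, orientability or depth, and the osculating groups may vary from point to point.

Taking $G$ trivial gives $\rho_R=0$. Hence all the residue invariants of [Po1] vanish: those of the $\bar\partial_b$-complex, those of Szegő projections of any level, and those of Rumin's complex.

**Corollary B.** *Let $S$ be an invariant, formally self-adjoint differential operator of Heisenberg order $q\ge1$. Suppose there is an invariant nonnegative Rockland differential operator $\Delta$ of order $2kq$ with $\Delta S=S\Delta=S^{2k+1}$. Then*

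$$\eta_g(s)=\sum_{\lambda\ne0}\operatorname{sgn}(\lambda)\,\operatorname{tr}\big(g|_{\ker(S-\lambda)}\big)\,|\lambda|^{-s}$$

*extends meromorphically to $\mathbb C$ and is holomorphic at $s=0$.*

If $S$ is Rockland, take $\Delta=S^2$. For the middle Rumin operator on a contact manifold of dimension $4n-1$, or on a $(2,3,5)$ manifold, take the Rumin–Seshadri Laplacian. This answers the question in [BHR].

### Method

Our localized residues follow the construction of Savin and Schrohe [SS], which builds on work of Grubb–Seeley and Dave. They expand a trace twisted by a symmetry with respect to an auxiliary operator, and localize the expansion at the fixed points. They then exploit the fact that the logarithmic coefficient does not depend on the auxiliary choice.

Our proof uses a similar independence, with two auxiliary scales at once: a hypoelliptic scale $t$ and an elliptic scale $u$.

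1. We express $\operatorname{res}_gP$ as the coefficient of $\log t$ in a formal twisted determinant (§4).
2. This coefficient is independent of $u$. Letting $u\to0$ makes the osculating groups abelian (§5).
3. There the determinant reduces to the eta invariant of a Dirac operator for a family of Riemannian metrics. Its variation is a Chern–Simons integral, which is a Laurent polynomial in $t$ and so contains no logarithm (§6).

The deformation to abelian groups comes from index theory [Ni, vE]. The reduction to Dirac operators follows [APS]. Laurent expansions of eta invariants under rescaling of a contact metric appear in [BHR].

## 2. The localized residue

### 2.1 The calculus

Choose an invariant metric on $M$. Let $V_i$ be the orthogonal complement of $H^{i-1}$ in $H^i$, and let $\delta_t$ act by $t^i$ on $V_i$. Put $d=\dim M$ and $Q=\sum i\operatorname{rk}V_i$. Choose an invariant connection preserving each $V_i$, with exponential map $\exp_x$ and local inverse $\log_x$.

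The bundle $E$ is an equivariant summand of $M\times W$ for a finite-dimensional unitary representation $W$. We extend operators by zero, so all kernels take values in $\operatorname{End}W$.

Put $\rho=u\delta_t$. For $a\in C_c^\infty(TM)$ and small $\rho$, let $\operatorname{Op}_{t,u}(a)$ be the operator with kernel

$$t^{-Q}u^{-d}\,a(\rho^{-1}\log_xy).$$

For $v,w\in T_xM$ put

$$\mu_{t,u}(v,w)=\rho^{-1}\log_{\exp_x\rho v}(\exp_x\rho w)\in TM .$$

Let $\mathcal J$ be the algebra of smooth compactly supported kernels on the tangent groupoid over $0\le t\le1$. Concretely, its elements are smooth families $(A_t)_{0<t\le1}$ of smoothing operators which, for small $t$, equal $\operatorname{Op}_{t,1}(a(\cdot,t))$ with $a\in C_c^\infty(TM\times[0,1])$.

A *family of order $m$* is the restriction to $0\le t\le1$ of a properly supported, essentially homogeneous distribution of weight $m$ on this groupoid [EY2]. We use three published facts.

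**(F1)** [EY1] The map $\mu_{t,1}$ extends smoothly to $t=0$, and $\mu_{0,1}(v,w)=v^{-1}w$. The product is that of the osculating graded nilpotent group, in exponential coordinates. This expresses smoothness of division in the tangent groupoid.

**(F2)** [EY2] The space $\Psi_H^m$ consists of the values $A_1$ of families $\mathbb A=(A_t)$ of order $m$. For small $t$ such a family is $\operatorname{Op}_{t,1}(a)$, where $a$ is a compactly supported distribution in $v$, smooth in $(x,t)$ up to $t=0$. It satisfies $(t\partial_t-m)\mathbb A\in\mathcal J$. The families of order $0$ form an algebra in which $\mathcal J$ is a two-sided ideal.

**(F3)** [DH, Theorem 2 and Lemma 5] For $A\in\Psi^0_H$ and $\Delta$ as in (1), the operators $A\Delta^{-z/m}$ form a holomorphic family. Thus they are the values at $t=1$ of families $\mathbb A(z)$ of order $-z$ such that $J(z)=(t\partial_t+z)\mathbb A(z)\in\mathcal J$ is entire in $z$. Here powers of $\Delta$ are zero on $\ker\Delta$.

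### 2.2 Products and localized traces

The substitution $y=\exp_x\rho v$ gives $\operatorname{Op}(a)\operatorname{Op}(b)=\operatorname{Op}(a\star b)$, where

$$(a\star b)(w)=\int_{T_xM}a(v)\,b(\mu_{t,u}(v,w))\,j(\rho v)\,dv\tag{2}$$

and $j$ is the Jacobian of $\exp_x$.

Let $Z$ run through the components of the fixed set $M^g$. The bundle $TZ$ and its orthogonal complement $\nu$ are preserved by $\rho$. Write $\det(\rho|_{TZ})=t^{Q_Z}u^{d_Z}$.

For small $\rho$, the kernel of $\operatorname{Op}(a)$ at $(g^{-1}x,x)$ vanishes unless $x$ is near $M^g$. Substituting $x=\exp_y\rho v$ with $v\in\nu_y$ gives $\operatorname{Tr}(g\operatorname{Op}(a))=\tau(a)$, where

$$\tau(a)=\sum_Zt^{-Q_Z}u^{-d_Z}\int_Z\int_{\nu_y}\operatorname{tr}\big(g\,a(\mu_{t,u}(g^{-1}v,v))\big)\,j_Z(\rho v)\,dv\,dy.\tag{3}$$

Here $\rho v$ ranges over a fixed tubular neighbourhood, whose Jacobian is $j_Z$.

We need three properties of $\mu$.

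**(i) Boundary values.** We have $\mu_{t,u}(v,w)=u^{-1}\mu_{t,1}(uv,uw)$ and $\mu_{t,1}(0,0)=0$. So $\mu$ is smooth up to $t=0$ and $u=0$ jointly. Moreover,

$$\mu_{t,0}(v,w)=w-v,\qquad \mu_{0,u}(v,w)=v^{-1}\cdot_uw,$$

where $\cdot_u$ is the group law whose Lie bracket is $u$ times the osculating bracket.

**(ii) Taylor coefficients.** In a local graded frame, $\mu_{t,u}$ has base point $\exp_x\rho v$ and fibre coordinate $\rho^{-1}f(x,\rho v,\rho w)$, with $f$ smooth. Hence its Taylor coefficients at $t=0$ are polynomials in $(v,w,u)$. Its Taylor coefficients at $u=0$ are polynomials in $(v,w,t,t^{-1})$. By (i), no negative powers of $t$ occur.

**(iii) Properness.** For $v\in\nu$, the $V_i$-component of $\mu_{0,u}(g^{-1}v,v)$ is $(1-g^{-1})v_i$ plus a polynomial in $u,v_1,\dots,v_{i-1}$. Since $1-g^{-1}$ is invertible on $\nu$, this vector is nonzero for $v\ne0$. Induction on $i$ also gives

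$$|v|\le C\big(1+|\mu_{0,u}(g^{-1}v,v)|\big)^C\qquad(0\le u\le1).$$

It follows that, for fixed $u>0$, the integrand of (3) has bounded support as $t\to0$. Indeed, write $\rho v=\delta_s\omega$ with $|\omega|=1$. The argument of $a$ is then $u^{-1}\delta_{s/t}\,\mu_{s,1}(g^{-1}\omega,\omega)$. Since $|\mu_{s,1}(g^{-1}\omega,\omega)|$ is bounded below for small $s$, the ratio $s/t$ is bounded on the support.

In particular, $t^Q\operatorname{Tr}(gJ_t)$ is smooth on $[0,1]$ for $J\in\mathcal J$, and it depends continuously on $J$.

### 2.3 Definition of the residue

Write $[t^0]$ for the constant coefficient of an expansion at $t=0$. For $A\in\Psi^0_H$, choose a family $\mathbb A$ of order $0$ with $A_1=A$, and set

$$\operatorname{res}_gA=[t^0]\operatorname{Tr}(g\,t\partial_tA_t).\tag{4}$$

**Lemma 1.** *A family of order $0$ whose value at $t=1$ is smoothing belongs to $\mathcal J$. The number (4) depends only on $A$ modulo smoothing operators. The function $\operatorname{Tr}(gA\Delta^{-z/m})$ is meromorphic with at most simple poles, and (1) holds.*

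*Proof.* Suppose $A_1$ is smoothing. Integrating $t\partial_t\mathbb A\in\mathcal J$ shows that the kernel of $A_t$ is smooth for $t>0$. For $t\le\varepsilon$ write $A_t=\operatorname{Op}_{t,1}(a)$ and $t\partial_tA_t=\operatorname{Op}_{t,1}(b)$. Then

$$a(v,t)=(t/\varepsilon)^Qa(\delta_{t/\varepsilon}v,\varepsilon)-\int_t^\varepsilon(t/s)^Q\,b(\delta_{t/s}v,s)\,\frac{ds}s .$$

The integrand is a smooth function of $(v,t/s,s)$ times $ds/s$. By the singular asymptotics lemma [BS], such an integral is the sum of a smooth function and $\log t$ times a smooth function. So $a=a'+a''\log t$, with $a',a''$ smooth up to $t=0$.

By (F2), $a$ is smooth in $t$ as a distribution in $v$. Therefore $a''$ vanishes to infinite order at $t=0$, and $a$ is smooth. This proves the first claim.

The second claim follows because $[t^0]\,t\partial_t\operatorname{Tr}(gJ_t)=0$ for $J\in\mathcal J$.

For the third, (F3) gives $\partial_t(t^zA_t(z))=t^{z-1}J_t(z)$. For $x\ne y$, the kernel of $A_t(z)$ at $(x,y)$ vanishes when $t$ is small. Hence the identity

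$$A\Delta^{-z/m}=\int_0^1t^{z-1}J_t(z)\,dt$$

holds off the diagonal. For large $\operatorname{Re}z$ both kernels are continuous, so it holds everywhere.

Now insert $\operatorname{Tr}(gJ_t(z))\sim\sum_{k\ge-Q}c_k(z)t^k$, where the $c_k$ are entire. This gives the continuation, with singular terms $c_k(z)/(z+k)$. The residue at $0$ is $c_0(0)=\operatorname{res}_gA$. ∎

## 3. Formal calculi with two scales

Let $\mathcal S$ be the space of $G$-invariant $\operatorname{End}W$-valued Schwartz functions on $TM$. Put

$$\mathcal A=C^\infty([0,1]_u;\mathcal S)[[t]],\qquad \mathcal A_1=\mathcal S[[t]],\qquad \mathcal B=\mathcal S[t,t^{-1}][[u]],\qquad \mathcal C=\mathcal S[[t,u]].$$

Define a product and a functional $\tau$ on each space by Taylor expanding the integrands of (2) and (3) in its formal variables. On $\mathcal A_1$ we set $u=1$.

The operations $t\partial_t$ and $u\partial_u$ on operators correspond to the following operations on symbols:

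$$\partial a=t\partial_ta-Qa-\sum n_jv_j\partial_{v_j}a,\qquad \partial'a=u\partial_ua-d\,a-\sum v_j\partial_{v_j}a .$$

Here $n_j$ is the weight of the coordinate $v_j$ in a graded frame.

**Lemma 2.** *Each of these spaces is an associative algebra on which $\tau$ is a trace. The maps $\partial,\partial'$ are commuting derivations, with $\tau\partial=t\partial_t\tau$ and $\tau\partial'=u\partial_u\tau$. (On $\mathcal A_1$ only $\partial$ is defined.) The natural maps*

$$\mathcal J^G\to\mathcal A_1\leftarrow\mathcal A\to\mathcal C\supset\mathcal S[t][[u]]\subset\mathcal B$$

*respect the product, $\tau$ and $\partial$. Also $\tau(\mathcal A)\subset t^{-Q}u^{-d}C^\infty[0,1][[t]]$.*

*Proof.* By (i) and (ii), each $t$-coefficient of (2) is locally a finite sum of integrals

$$\int p(x,v,w,u)\,a(v)\,(D^\alpha b)(v^{-1}\cdot_uw)\,dv,$$

with $p$ polynomial in $(v,w,u)$. The map $(v,w)\mapsto(v,v^{-1}\cdot_uw)$ and its inverse are polynomial. So these integrals are continuous bilinear maps on Schwartz functions. By (ii) and (iii), the coefficients of (3) are also continuous on Schwartz functions.

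For compactly supported symbols and fixed $u>0$, the asserted identities are the $t$-expansions of identities between invariant smoothing operators. By density and continuity they hold in $\mathcal A$. They pass to the quotients $\mathcal A_1$ and $\mathcal C$.

For $\mathcal B$, argue in the same way with $t>0$ fixed and $u\to0$. The subspace $\mathcal S[t][[u]]$ is a subalgebra by (ii). Its two induced structures agree because mixed partial derivatives of $\mu$ commute. ∎

For invertible $U$ in $1+\mathcal A$, $1+\mathcal A_1$, $1+\mathcal B$ or $1+\mathcal C$, put

$$\beta(U)=\tau(U^{-1}\partial U).$$

One may think of $[t^0]\beta(U)$ as the coefficient of $\log t$ in $\operatorname{Tr}(g\log U)$. Lemma 2 gives

$$u\partial_u\beta(U)=t\partial_t\,\tau(U^{-1}\partial'U),\qquad \partial_s\beta(U_s)=t\partial_t\,\tau(U_s^{-1}\partial_sU_s),\tag{5}$$

the second for any smooth path $U_s$ with smooth inverse. The right-hand sides have no $t^0$ term. This is the independence of auxiliary choices on which the proof rests.

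## 4. From a projection to an invertible element

Let $\mathcal N\to M\times[0,1]$ be the bundle of groups $(T_xM,\cdot_u)$, and let $\mathcal N_1$ be its restriction to $u=1$. Modulo $t$, the products of $\mathcal A$ and $\mathcal A_1$ are convolution on $\mathcal N$ and $\mathcal N_1$. Write $\|\cdot\|$ for the norm of the corresponding full $C^*$-algebras.

**Lemma 3.** *Let $a$ belong to $\mathcal A$ or $\mathcal A_1$, and suppose its $t^0$-coefficient $a_0$ has compact support.*

1. *If $1+a_0$ is invertible in the unitized $C^*$-algebra, then $1+a$ is invertible.*
2. *For every continuous seminorm $|\cdot|$, we have $\limsup_n|a^{\star n}|^{1/n}\le\|a_0\|$.*

*Proof.* First take a smooth compactly supported $c$ and its convolution powers

$$c^{*n}(w)=\int c(v_1)\cdots c(v_n)\,dv_1\cdots dv_{n-1},\qquad v_n=v_{n-1}^{-1}\cdots v_1^{-1}w .$$

Work in a local frame. By the Baker–Campbell–Hausdorff formula, $v_n$ is a polynomial of degree at most $N$ in $(v_1,\dots,v_{n-1},w)$. Likewise, $w$ is such a polynomial in $(v_1,\dots,v_n)$. The coefficients come from a finite set of smooth functions on the base, independent of $n$.

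Apply a fixed derivative in $w$ and the base variables to $c^{*n}$, and multiply by a fixed monomial in $w$. The result is a sum of $O(n^C)$ terms, each a uniformly bounded function on the base times a convolution $c_1*\dots*c_n$. In each term all but $C$ of the factors equal $c$. The others belong to a fixed finite set of compactly supported smooth functions.

On each fibre, $\|c_1*\dots*c_n\|_\infty$ is bounded by the $L^2$ norms of $c_1$ and $c_n$ times the operator norms of the remaining factors. Thus every Schwartz seminorm satisfies

$$\limsup_n|c^{*n}|^{1/n}\le\|c\|.\tag{6}$$

For part 1, approximate the inverse of $1+a_0$ by $1+b$, with $b$ smooth, invariant and compactly supported. The two products have the form $1-c$ with $\|c\|<1$. By (6) their Neumann series converge in the Schwartz topology. So $1+a$ is invertible modulo $t$, and a $t$-adic Neumann series gives its inverse.

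For part 2, (6) shows that the convolution inverse $b(z)$ of $1-za_0$ is holomorphic in the Schwartz topology for $|z|<1/\|a_0\|$. Write $(1-za)\star b(z)=1-e(z)$, with $e(z)=O(t)$. Then $(1-za)^{-1}=b(z)\star\sum e(z)^{\star n}$ is holomorphic on the same disc, coefficient by coefficient in $t$. Its Taylor coefficients in $z$ are the $a^{\star n}$, so Cauchy's estimates finish the proof. ∎

**Proposition 4.** *For $P$ as in Theorem A, there is an invertible $U\in1+\mathcal A_1$ such that the $t^0$-coefficient of $U-1$ has compact support and*

$$[t^0]\beta(U)=2\pi i\operatorname{res}_gP .$$

*Proof.* Choose a family $\mathbb P$ of order $0$ for $P$, and average it over $G$. By Lemma 1, $R=\mathbb P^2-\mathbb P$ lies in $\mathcal J$.

For a polynomial $F$ we therefore have $F(\mathbb P)\equiv F(0)+(F(1)-F(0))\mathbb P$ modulo $\mathcal J$. Apply $t\partial_t$ and take the twisted trace. Since $t\partial_tP_t$ is smoothing and $P_t$ commutes with $g$, cyclicity gives

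$$[t^0]\operatorname{Tr}\big(gF'(P_t)\,t\partial_tP_t\big)=(F(1)-F(0))\operatorname{res}_gP .$$

Hence, for polynomials $p$ and $q$,

$$[t^0]\operatorname{Tr}\big(g\,q(P_t)\,t\partial_t\,p(P_t)\big)=\operatorname{res}_gP\int_0^1q(z)p'(z)\,dz.\tag{7}$$

Let $R_0$ be the leading coefficient of $R$ in $\mathcal A_1$. Fix $r>\max(1,\|R_0\|)$, and put $\Omega=\{z:|z^2-z|<r\}$. Decomposing under $z\mapsto1-z$, we can write any holomorphic $F$ on $\Omega$ with $F(0)=F(1)=0$ as

$$F(z)=\sum_{n\ge1}(\alpha_n+\alpha_n'z)(z^2-z)^n,$$

where both coefficient series have radius of convergence at least $r$. By Lemma 3(2), the series

$$F(\mathbb P):=\sum_{n\ge1}(\alpha_nR+\alpha_n'\,\mathbb PR)\,R^{n-1}$$

converges in $\mathcal A_1$ and depends continuously on $F$. This map is multiplicative on polynomials, and therefore on all such $F$.

Choose a polynomial $p$ with $p(0)=p(1)=1$ that is so close to $e^{2\pi iz}$ on $\overline\Omega$ that it has no zeros there and $\int_0^1p'/p=2\pi i$. Put $U=p(\mathbb P)$. Its inverse is the limit of $q_n(\mathbb P)$, where the polynomials $q_n$ converge to $1/p$ on $\Omega$ and satisfy $q_n(0)=q_n(1)=1$. Now pass to the limit in (7). ∎

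## 5. Deforming the osculating groups

The next lemma is an equivariant form of the Connes–Thom argument in [Ni]. We use two published results.

- A twisted action of a second countable locally compact group on a separable $C^*$-algebra becomes exterior equivalent to an ordinary action after tensoring with the compact operators $\mathcal K$ [PR].
- Let such a group $\Lambda$ be amenable and act on a separable $C^*$-algebra $C$. If $K_*(C\rtimes\Gamma)=0$ for all compact subgroups $\Gamma$, then $K_*(C\rtimes\Lambda)=0$ [CEO, HK].

**Lemma 5.** $K_*^G\big(C^*(\mathcal N|_{M\times[0,1)})\big)=0$.

*Proof.* Cover $M$ by finitely many tubes $G\times_\Gamma\Sigma$, where $\Gamma$ is a stabilizer and $\Sigma$ is a ball in a representation of $\Gamma$. By Mayer–Vietoris it suffices to treat all invariant open subsets $G\times_\Gamma\Sigma'$ of one tube. By the induction isomorphism, we may then replace $G$ by $\Gamma$ and the base by $Y=\Sigma'\times[0,1)$.

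Over $Y$, each $V_i$ is equivariantly trivial, with fibre a representation $\mathfrak n_i$. Let $B_i$ be the $C^*$-algebra of the bundle of normal subgroups $\bigoplus_{j\ge i}V_j$ over $Y$. We show by descending induction that $K_*(B_i\rtimes\Gamma')=0$ for every closed $\Gamma'\subset\Gamma$.

The algebra $B_{N+1}=C_0(Y)$ is a cone, so it is equivariantly contractible.

The quotient of the $i$-th subgroup bundle by the next is the vector group $\mathfrak n_i$. The inclusion of $V_i$ is an equivariant smooth section of this quotient. So $B_i\rtimes\Gamma'$ is a twisted crossed product of $B_{i+1}$ by the amenable group $\Lambda=\mathfrak n_i\rtimes\Gamma'$, with trivial twist on $\Gamma'$.

Stabilize to obtain an ordinary action of $\Lambda$ on $C=B_{i+1}\otimes\mathcal K$. Every compact subgroup of $\Lambda$ is conjugate into $\Gamma'$. By the induction hypothesis, its crossed product with $C$ has zero $K$-theory. Therefore $K_*(B_i\rtimes\Gamma')=K_*(C\rtimes\Lambda)=0$. ∎

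**Proposition 6.** *After enlarging $W$ and replacing $U$ by $U\oplus1$, the element of Proposition 4 is the restriction to $u=1$ of an invertible $\widetilde U\in1+\mathcal A$.*

*Proof.* Write $U=\sum t^kU_k$. By Lemma 5 and the six-term sequence, the map $K_1^G(C^*\mathcal N)\to K_1^G(C^*\mathcal N_1)$ is onto. After stabilization, $U_0$ is therefore homotopic, through invariant invertibles, to the restriction of an invariant invertible.

Invertibles in the identity component lift under surjections. So $U_0$ itself is the restriction of an invariant invertible $V\in1+C^*\mathcal N\otimes\operatorname{End}W$.

Regard $U_0$ as constant in $u$. Then $V-U_0$ lies in the ideal corresponding to $u<1$. Approximate it by a smooth invariant $b$ with compact support in $u<1$, closely enough that $U_0+b$ is invertible. By Lemma 3(1), the element $\widetilde U=b+\sum t^kU_k$ has the required properties. ∎

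## 6. The elliptic side has no logarithm

The construction of $\mathcal B$ does not use the bracket condition. It makes sense for any closed Riemannian $G$-manifold $X$ with an invariant orthogonal splitting $TX=\bigoplus_{i\ge0}V_i$. We work in this generality.

For fixed $t$, the algebra $\mathcal B$ is the usual semiclassical calculus with Planck constant $u$. The operator $\operatorname{Op}_{t,u}(a)$ has symbol $\hat a(x,\delta_t\eta)$, where $\hat a$ is the fibrewise Fourier transform and we identify $TX$ with $T^*X$.

Call $U=1+\sum u^ka_k\in1+\mathcal B$ *admissible* if its leading symbol $\sigma=1+\hat a_0$ is independent of $t$ and pointwise invertible. Such a $U$ is invertible. Put

$$\ell(U)=[t^0u^0]\,\beta(U).$$

**Proposition 7.** *For every admissible $U$, we have $\ell(U)=0$.*

*Proof.* By (5), $\ell$ is constant along line segments of admissible elements. It is additive under direct sums. Homotopies of leading symbols can be approximated by piecewise linear ones. Hence $\ell(U)$ depends only on the class of $\sigma$, and $\ell$ defines a homomorphism $K^1_G(T^*X)\to\mathbb C$.

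In Steps 1–3 we assume that $X$ is odd-dimensional and has an invariant orientation.

**Step 1: generators.** Fix a smooth function $\chi$ increasing from $0$ to $1$, with $\chi'$ even and compactly supported. Put $f=e^{2\pi i\chi}$.

The Clifford form of the equivariant Thom isomorphism [Ka, §5] identifies $K_G^1(T^*X)$ with the odd $K$-group of the graded algebra of sections of $\mathrm{Cl}(T^*X)$. The volume element is invariant, odd and central. So this group is the Grothendieck group of equivariant module bundles over the even Clifford algebra.

Consequently, $K_G^1(T^*X)$ is generated by the symbols $f(\gamma(\xi))$. Here $\gamma$ is Clifford multiplication on an equivariant Clifford module $\mathcal E$, normalized by $\gamma(\xi)^*=\gamma(\xi)$ and $\gamma(\xi)^2=|\xi|^2$. Fix such a module.

**Step 2: a Dirac representative.** Let $h_t$ be the metric $|v|_t=|\delta_t^{-1}v|$. Its volume form is a constant multiple of that of $h_1$. Both $h_t$ and its inverse are Laurent polynomials in $t$. Thus its Levi-Civita connection, transported by $\delta_t$, has the form

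$$\nabla^t=\delta_t^{-1}\nabla^{h_t}\delta_t=\nabla^1+\alpha_t,$$

where $\alpha_t$ is a Laurent polynomial with coefficients in $\Omega^1(X;\mathfrak{so}(TX))$.

Fix an invariant Clifford connection on $\mathcal E$ for $h_1$. Add to it the image of $\alpha_t$ under the standard embedding of $\mathfrak{so}$ in the Clifford algebra. This gives a Clifford connection for $h_t$ with the same twisting curvature. Its Dirac operator $D_t$ has principal symbol $\gamma(\delta_t\eta)$, and its coefficients are Laurent polynomials in $t$.

We apply the semiclassical functional calculus [DS, Chapter 8] to $f(uD_t)-1$. In a chart, each term of its symbol is the Helffer–Sjöstrand integral of a finite sum of products. The factors are $(z-\gamma(\delta_t\eta))^{-1}$ and derivatives of the full symbol of $uD_t$. So each term is a finite sum

$$\sum_jt^jb_j(x,\delta_t\eta),$$

with $b_j$ smooth and compactly supported in the fibre.

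Passing to exponential coordinates applies differential operators whose coefficients are polynomial in $\eta$ and independent of $t$. These preserve the displayed form. The expansion is locally uniform in $t$, with all $t$-derivatives.

Hence $f(uD_t)$ defines an admissible $U$ with leading symbol $f(\gamma(\xi))$. Moreover, $\beta(U)$ is the expansion as $u\to0$ of

$$\operatorname{Tr}\big(g\,f(uD_t)^{-1}\,t\partial_tf(uD_t)\big)=2\pi i\,tu\operatorname{Tr}\big(g\dot D_t\,\chi'(uD_t)\big).\tag{8}$$

**Step 3: computing the constant term.** Locally in $t$, choose $\kappa>0$ with $\pm\kappa\notin\operatorname{spec}D_t$. Let $\operatorname{Tr}'$ omit the eigenvalues in $[-\kappa,\kappa]$. This changes (8) by $O(u)$. Put $\eta_t^\kappa(s)=\operatorname{Tr}'(gD_t|D_t|^{-s-1})$. For large $\operatorname{Re}s$,

$$\partial_t\eta^\kappa_t(s)=-s\operatorname{Tr}'(g\dot D_t|D_t|^{-s-1})$$

and

$$\int_0^\infty u^s\operatorname{Tr}'\big(g\dot D_t\chi'(uD_t)\big)\,du=\Big(\int_0^\infty\lambda^s\chi'(\lambda)\,d\lambda\Big)\operatorname{Tr}'(g\dot D_t|D_t|^{-s-1}).$$

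Continue these identities to $s=0$, where the equivariant eta function of a Dirac operator is regular [Do, Zh]. Compare residues in the second identity, using $\int_0^\infty\chi'=\frac12$. We obtain

$$[u^0]\beta(U)=-\pi i\,t\partial_t\eta_t^\kappa(0).\tag{9}$$

Next apply the equivariant Atiyah–Patodi–Singer theorem [Do], with the local index formula [BGV, Chapter 6], to a cylinder joining $h_1$ to $h_t$. For $\xi_t=\frac12\big(\eta_g(D_t)+\operatorname{tr}g|_{\ker D_t}\big)$, it states that

$$\xi_t-\xi_1-\mathrm{cs}(t)$$

is the value at $g$ of a virtual character of $G$. Here $\mathrm{cs}(t)$ is the integral over $X^g$ of the transgression of the fixed-point index form from $\nabla^1$ to $\nabla^t$.

That index form is an invariant polynomial in the curvature of $TX|_{X^g}$, multiplied by the closed form determined by the fixed twisting curvature. By Stokes' theorem, we may compute $\mathrm{cs}(t)$ along the linear path $\nabla^1+s\alpha_t$. The integrand is then polynomial in $\alpha_t$ and its first derivatives. So $\mathrm{cs}(t)$ is a Laurent polynomial in $t$.

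Locally, $\frac12\eta_t^\kappa(0)-\mathrm{cs}(t)$ is continuous and takes values in a countable set. It is therefore constant. Now (9) gives

$$[u^0]\beta(U)=-2\pi i\,t\partial_t\,\mathrm{cs}(t),$$

which has no $t^0$ term. This proves the proposition when $X$ is odd-dimensional with an invariant orientation.

**Step 4: adding a circle.** Let $\epsilon:G\to\{\pm1\}$ be a character. Let $G$ act on $S^1=\mathbb R/2\pi\mathbb Z$ by multiplication by $\epsilon$, and give $TS^1$ weight $0$. We claim that the proposition for $X\times S^1$ implies it for $X$.

Put $L=x+u\partial_x$ on $L^2(\mathbb R)$. Choose a smooth $\vartheta$ with $\vartheta(\lambda)=0$ for $\lambda\le\frac12$ and $\vartheta(\lambda)=\pi/2$ for $\lambda\ge1$. Put $\phi=\cos\vartheta$ and $\psi=\lambda^{-1/2}\sin\vartheta$. The column

$$I=\begin{pmatrix}\phi(L^*L)\\ L\psi(L^*L)\end{pmatrix}$$

is an isometry. Hence $e=II^*$ is an invariant projection on $L^2(\mathbb R)\otimes(\mathbb C\oplus\epsilon)$. With $e_\infty=\operatorname{diag}(0,1)$, we have

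$$e-e_\infty=\begin{pmatrix}\phi^2(L^*L)&(\phi\psi)(L^*L)L^*\\ L(\phi\psi)(L^*L)&-\phi^2(LL^*)\end{pmatrix}.$$

Its full semiclassical symbol is supported in the unit disc. We may therefore regard it as an element of $\mathcal B(S^1)$, and $\partial e=0$. In the Hermite basis,

$$\tau(e-e_\infty)=\sum_{k\ge0}\epsilon(g)^k\phi^2(2ku)-\sum_{k\ge0}\epsilon(g)^{k+1}\phi^2\big((2k+2)u\big)=1 .$$

Given an admissible $U$ on $X$, put

$$U_e=1+(U-1)\otimes e,\qquad U_\infty=1+(U-1)\otimes e_\infty,\qquad U'=U_eU_\infty^{-1}.$$

Then $U'-1=\big((U-1)\otimes(e-e_\infty)\big)U_\infty^{-1}$ lies in $\mathcal B(X)\otimes\mathcal B(S^1)$, and $U'$ is admissible on $X\times S^1$. Also,

$$U'^{-1}\partial U'=U_\infty\big(U^{-1}\partial U\otimes(e-e_\infty)\big)U_\infty^{-1}.$$

Taking traces gives $\beta(U')=\beta(U)$, which proves the claim.

**Step 5: the general case.** The group $G\times\{\pm1\}$ acts on the orientation cover of $X$, with $-1$ acting as the deck transformation. Elements of $\mathcal B$ lift to the cover. The preimage of $X^g$ is the disjoint union of the fixed sets of $(g,1)$ and $(g,-1)$. By (3), the trace for $g$ is the average of the traces for these two elements.

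We may therefore assume that $X$ is oriented and that $G$ acts on the orientation by a character $\epsilon$. Step 4 with this character reduces us to an invariant orientation. If necessary, Step 4 with the trivial character then makes the dimension odd. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** Take $U$ and $\widetilde U$ from Propositions 4 and 6. The function $[t^0]\beta(\widetilde U)$ belongs to $u^{-d}C^\infty[0,1]$. By (5) it is constant in $u$, and at $u=1$ it equals $2\pi i\operatorname{res}_gP$. So the image $\widehat U\in1+\mathcal C$ of $\widetilde U$ satisfies

$$2\pi i\operatorname{res}_gP=[t^0u^0]\,\beta(\widehat U).$$

Let $U_{00}\in1+\mathcal S$ be the constant term of $\widehat U$. It is invertible for abelian convolution, so it is admissible and is invertible in $1+\mathcal S[t][[u]]$.

The segment from $U_{00}$ to $\widehat U$ consists of invertibles in $1+\mathcal C$. The coefficients of their inverses are polynomial in the parameter of the segment. By (5), Lemma 2 and Proposition 7,

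$$[t^0u^0]\,\beta(\widehat U)=[t^0u^0]\,\beta(U_{00})=\ell(U_{00})=0 .\qquad∎$$

**Proof of Corollary B.** The operator $S$ preserves the finite-dimensional eigenspaces of $\Delta$. On the eigenspace with eigenvalue $\lambda'$, every nonzero eigenvalue $\lambda$ of $S$ satisfies $\lambda^{2k}=\lambda'$. Hence $F=S\Delta^{-1/2k}\in\Psi_H^0$ is the sign of $S$, and

$$\eta_g(s)=\operatorname{Tr}(gF\Delta^{-s/2k}).$$

By Lemma 1, $\eta_g$ is meromorphic, with at most a simple pole at $0$ of residue $q^{-1}\operatorname{res}_gF$. Since $F^3=F$, the operators $P_\pm=\frac12(F^2\pm F)$ are invariant projections in $\Psi^0_H$, and $F=P_+-P_-$. Theorem A gives $\operatorname{res}_gF=0$. ∎
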